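\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\LL}{\mathfrak{L}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\UU}{\mathcal{U}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ord}{ord}

\newtheorem{tm}{Theorem}[section]
\newtheorem{proposition}[tm]{Proposition}
\newtheorem{lemma}[tm]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{Isogenies of prime degree over the $\Z_p$-extensions of $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $p$ be any prime and let $\Q_{\infty,p}$ be the $\Z_p$-extension of $\Q$. We prove that the primes $\ell$ for which some elliptic curve over $\Q_{\infty,p}$ has an $\ell$-isogeny over that field form a set of density zero.
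\end{abstract}
\maketitle

\section{Introduction}

Fix a prime $p$. The field $\Q(\mu_{p^\infty})$ has exactly one subfield with Galois group $\Z_p$ over $\Q$. We write $K_\infty=\Q_{\infty,p}$ for it, and $K_n$ for its subfield of degree $p^n$. These fields are totally real, $p$ is totally ramified in them, and no other prime ramifies.

Mazur \cite{mazur} proved that no elliptic curve over $\Q$ has a rational isogeny of prime degree $\ell>163$. Over a number field, Momose \cite{momose} sorted the isogenies of large prime degree into three types. Those of Type 1 resemble torsion points, and those of Type 3 need the field to contain an imaginary quadratic field. Those of Type 2 force many small primes to be inert in $\Q(\sqrt{-\ell})$, and Larson and Vaintrob \cite{lv} bounded their degree using the generalized Riemann hypothesis; see also \cite{david,bd}.

All these bounds grow with the field, so they exclude no prime over $K_\infty$. The argument for Type 2 has no analogue there, because every prime of $K_\infty$ not above $p$ has an infinite residue field. The known results over $K_\infty$ concern one level at a time. For instance, the theorems of Kato and Rohrlich \cite{kato,rohrlich}, with that of Faltings, show that $X_0(\ell)(K_\infty)$ is finite when the genus is at least $2$, and Thorne \cite{thorne} studied $X_0(15)(K_\infty)$ in order to prove modularity over $K_\infty$.

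We prove Mazur's theorem over $K_\infty$ for \emph{almost all} primes, meaning all primes outside a set of natural density zero. The curves need not be defined over $\Q$, and nothing is assumed about their reduction.

\begin{tm}\label{main}
For almost all primes $\ell$, no elliptic curve over $K_\infty$ has an $\ell$-isogeny defined over $K_\infty$. Equivalently, $X_0(\ell)(K_\infty)$ consists of the two cusps.
\end{tm}

The proof rests on two further theorems. For each $\ell$ fix a place $\LL$ of $\Qbar\subset\mathbb C$ above $\ell$, and let $\omega$ denote both the mod $\ell$ cyclotomic character and its Teichm\"uller lift. Let $\XX_n$ be the set of characters of $\Gal(K_n/\Q)$ of order $p^n$, viewed as Dirichlet characters.

\begin{tm}\label{nonvan}
Let $g$ be a normalized cuspidal eigenform of level $1$ and weight $m+2$, where $4\mid m$, and let $\nu\in\{0,m/2\}$. There is an integer $n_0\geq0$, equal to $0$ if $\nu=0$, with the following property. For almost all $\ell$ there is a newform $f\equiv g\pmod\LL$ of weight $2$, level $\ell$ and character $\omega^m$ such that
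\[L(f,\omega^{-\nu}\chi,1)\neq0\quad\text{for all }\chi\in\XX_n\text{ with }p^{n_0}<p^n\leq\ell^7.\]
\end{tm}

A non-cuspidal point $x\in X_0(\ell)(K_\infty)$ is represented by an elliptic curve $E$ with a subgroup $C$ of order $\ell$, both defined over $\Q(x)$ \cite[VI.3.2]{dr}. Choose any such pair, and let $\lambda_x$ be the character by which $\Gal(\Qbar/\Q(x))$ acts on $C$. The next theorem removes Type 2.

\begin{tm}\label{typetwo}
Let $m$ be a positive multiple of $24$. For almost all $\ell$, no non-cuspidal point $x\in X_0(\ell)(K_\infty)$ satisfies $\lambda_x^m=\omega^{m/2}$.
\end{tm}

\begin{remark}
The conjugates of a Type 2 point all lie on one circle in a supersingular annulus at $\ell$. We prove Theorem \ref{typetwo} by integrating two forms from Theorem \ref{nonvan} on that circle. Arguments at the prime of the level go back to Merel \cite{merel}, who also used Kato's theorem, and Parent \cite{parent}; see also \cite{yap}. We do not prove that the exceptional set in Theorem \ref{main} is finite. Section \ref{sec:examples} says which primes are left out.
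\end{remark}

\section{Notation and auxiliary results}

Our conventions are these.
\begin{itemize}
\item $G_K=\Gal(\Qbar/K)$. Dirichlet characters are identified with characters of $G_\Q$ through arithmetic Frobenius elements.
\item $N_n=p^{n+1}$, except that $N_n=2^{n+2}$ if $p=2$. For $n\geq1$ the characters in $\XX_n$ are even, of conductor $N_n$.
\item $H_n$ is the kernel of $(\Z/N_n\Z)^\times\to\Gal(K_n/\Q)$. Its order is $e=\max(2,p-1)$. An integer $r>1$ whose class lies in $H_n$ has $r^e>N_n$.
\item $h_n$ is the class number of $K_n$, and $\mathfrak p$ is its prime above $p$.
\item $w(\ell)$ is the number of primes of $K_\infty$ above $\ell\neq p$. Thus $w(\ell)\geq p^t$ if and only if $\ell\in H_t$, and these primes have density $p^{-t}$.
\item $X_1(\ell)$ is the model over $\Q$ classifying pairs $(E,P)$ with $P$ of order $\ell$. Hecke operators act covariantly on $J_1(\ell)$, as in \cite{ds}, and $\langle a\rangle(E,P)=(E,aP)$.
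\item For a weight $2$ newform $f=\sum a_rq^r$ of level $\ell$ we put $\alpha_f=f\,dq/q$, and $V_f$ is the $f$-eigenspace of $J_1(\ell)(\Qbar)\otimes\Qbar$. At a finite place, $\int_y^{y'}\alpha_f$ is the abelian logarithm of the class of $y'-y$, evaluated on $\alpha_f$.
\item Implied constants, and the meaning of ``$\ell$ is large'', may depend on $p$ and on anything fixed before $\ell$. They never depend on the layer $n$ unless it has been fixed.
\end{itemize}

We begin with the results that we quote.

\begin{proposition}\cite[\S\S1.2--1.3]{david}\label{local}
Let $\ell\geq17$ be unramified in a number field $K$, and let $\lambda$ be the character of $G_K$ on the kernel of an $\ell$-isogeny of $E/K$.
\begin{enumerate}
\item The character $\lambda^{12}$ is unramified outside $\ell$. On inertia at $\mathfrak l\mid\ell$ it equals $\omega^{a_{\mathfrak l}}$, with $a_{\mathfrak l}\in\{0,4,6,8,12\}$.
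\item If $a_{\mathfrak l}=6$, then $\ell\equiv3\pmod4$, $j(E)\equiv1728\pmod{\mathfrak l}$, and $E$ acquires good supersingular reduction over an extension of $K_{\mathfrak l}^{\mathrm{nr}}$ of degree $4$.
\item Let $\sigma$ be a Frobenius element at a prime of norm $r$ not above $\ell$. If the reduction is potentially multiplicative, then $\lambda(\sigma)^2\in\{1,r^2\}$. Otherwise $\lambda(\sigma)$ is a root of $X^2-bX+r$ for an integer $b$ with $b^2\leq4r$.
\end{enumerate}
\end{proposition}

\begin{tm}\cite[Theorem 14.2, Corollary 14.3]{kato}\label{kato}
If $\xi$ is a Dirichlet character with $L(f,\xi^{-1},1)\neq0$, then $G_\Q$ has no eigenvector in $V_f$ with character $\xi$.
\end{tm}

This is Kato's theorem over $\Q$ for the newform attached to $f\otimes\xi^{-1}$. With our conventions, an arithmetic Frobenius at $r$ has trace $a_r$ on the $f$-part of the Tate module \cite[\S9.5]{ds}.

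\begin{tm}\cite[Theorem 9.2]{edix}, \cite[Theorem 2.5.7]{ec}\label{multone}
Let $g$ be a normalized cuspidal eigenform of level $1$ and weight $m+2<\ell$ whose mod $\LL$ Galois representation is irreducible. There is a newform $f$ of weight $2$, level $\ell$ and character $\omega^m$ with $a_r(f)\equiv a_r(g)\pmod\LL$ for all $r\geq1$. If $\mathfrak m$ is the corresponding maximal ideal of the Hecke algebra, then $J_1(\ell)[\mathfrak m]$ has dimension $2$ over its residue field.
\end{tm}

For fixed $g$ the irreducibility holds for large $\ell$ \cite{ribet}. Put $S(z)=-1/z$. By \cite[Theorem 2.1]{al}, such a form $f$ satisfies
\begin{equation}\label{fricke}
f|_2S=c_f\sum_{r\geq1}\overline{a_r}\,q^{r/\ell},\qquad\text{with }\ell^2c_f\text{ a non-zero algebraic integer}.
\end{equation}

\begin{proposition}\cite[Proposition 7.3]{stoll}\label{stoll}
Let $\alpha$ be a holomorphic differential on a smooth projective curve over an $\ell$-adic field. Suppose that $\alpha=dF$ on an open annulus with coordinate $u$, where $F$ is a Laurent series in $u$. Then $\int_y^{y'}\alpha=F(y')-F(y)$ for points of the annulus with $|u(y)|=|u(y')|$.
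\end{proposition}

\begin{tm}\cite{washington,mo1,mo2}\label{classno}
For each prime $s$, the power of $s$ dividing $h_n$ is bounded as $n$ varies. If $s$ divides some $h_n$, then $s\neq p$ and $\log s\ll w(s)\log(2w(s))$.
\end{tm}

The last assertion is a weak form of the explicit bound of Morisawa and Okazaki, which refines work of Horie. It has the following consequence.

\begin{lemma}\label{gcd}
For every $\varepsilon>0$ there is an integer $M\geq1$ such that, outside a set of primes $\ell$ of upper density at most $\varepsilon$, we have $\gcd(\ell-1,h_n)\mid M$ for all $n$.
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the set of primes dividing some $h_n$. Those with $w(s)=p^t$ lie in $e$ classes modulo $N_t$, exceed $N_t^{1/e}$, and have $\log s\ll p^{2t}$. By the Brun--Titchmarsh inequality, the sum of their reciprocals is $\ll N_t^{-1/e}+(t+1)p^{-t}$. Hence $\sum_{s\in\mathcal S}1/s$ converges.

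Let $0<\delta<1/2$. By the upper bound sieve, the number of primes $\ell\leq X$ such that $\ell-1$ has a prime factor greater than $X^{1-\delta}$ is
\[\ll\sum_{a\leq X^\delta}\frac{X}{\varphi(a)\log^2X}\ll\frac{\delta X}{\log X}\]
for large $X$. The number such that $\ell-1$ has a prime factor $s\in\mathcal S$ with $Y<s\leq X^{1-\delta}$ is
\[\ll\frac{X}{\delta\log X}\sum_{s\in\mathcal S,\ s>Y}\frac1s.\]
The constants are absolute. Choose $\delta$ small and then $Y$ large, and let $M$ be the product over $s\leq Y$ of the largest power of $s$ dividing some $h_n$.
\end{proof}

\begin{lemma}\label{close}
Let $n\geq1$ and let $\sigma$ generate $\Gal(K_n/K_{n-1})$. Every integer $b$ of the completion $K_{n,\mathfrak p}$ satisfies $\ord_p(\sigma b-b)>1/(p-1)$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a primitive $N_n$-th root of unity. Then $\sigma$ lifts to $\zeta\mapsto\zeta\zeta_p$, for a primitive $p$-th root of unity $\zeta_p$. The extension $\Q_p(\zeta)/K_{n,\mathfrak p}$ is totally ramified of degree $e\geq2$, so $b\in\Z_p+(1-\zeta)^2\Z_p[\zeta]$. Therefore $(1-\zeta)(1-\zeta_p)$ divides $\sigma b-b$.
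\end{proof}

The very high layers are handled by Rohrlich's method of averaging over conjugate characters \cite{rohrlich}. Sharper uniform estimates are in \cite{pt}, but a crude one is enough here.

\begin{proposition}\label{high}
For large $\ell$, every $x\in X_0(\ell)(K_\infty)$ has $[\Q(x):\Q]\leq\ell^7$.
\end{proposition}

\begin{proof}
Let $p^n>\ell^7$ and $N=N_n$. We first show that $L(f,\chi,1)\neq0$ for all $\chi\in\XX_n$ and all newforms $f\in S_2(\Gamma_0(\ell))$. We have
\begin{equation}\label{afe}
L(f,\chi,1)=\sum_{r\geq1}\frac{a_r\chi(r)}{r}\exp\Big(\frac{-2\pi r}{A}\Big)\pm\frac{\chi(\ell)\tau(\chi)^2}{N}\sum_{r\geq1}\frac{a_r\overline\chi(r)}{r}\exp\Big(\frac{-2\pi r}{B}\Big),
\end{equation}
where $A=N^{3/2}$, $B=\ell N^{1/2}$, $\tau(\chi)$ is the Gauss sum, and the sign depends only on $f$.

The coefficient field of $f$ has degree at most $\ell$. So the conjugates of $\chi$ over it include $\chi\xi$ for all characters $\xi$ of $\Gal(K_t/\Q)$, for some $t<n$ with $N_t\gg N/\ell$. If $L(f,\chi,1)=0$, then all the $L(f,\chi\xi,1)$ vanish, by the algebraicity of modular symbols.

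Average \eqref{afe} over these characters. The average of $\chi\xi(r)$ is $\chi(r)$ if $r\in H_t$, and is $0$ otherwise. Since $|a_r|\ll r^{1/2+\varepsilon}$, the first sum contributes
\[1+O\big(N_t^{-1/(3e)}+A^{1/2+\varepsilon}/N_t\big)=1+o(1).\]
After opening the Gauss sums, the average of $\chi\xi(\ell)\tau(\chi\xi)^2\overline{\chi\xi}(r)$ is a sum of $O(\ell)$ Kloosterman sums modulo $N$ with unit arguments, multiplied by roots of unity. Each is $O(N^{1/2+\varepsilon})$. So the second term contributes $O(\ell^{3/2}N^{-1/4+2\varepsilon})=o(1)$. The average is therefore not zero, which proves the claim.

Now suppose that $\Q(x)=K_n$, and let $\sigma$ be as in Lemma \ref{close}. Only characters in $\XX_n$ occur in the class of $\sigma x-x$ in $J_0(\ell)(K_n)\otimes\Qbar$. By Theorem \ref{kato}, $\sigma x-x$ is a torsion point. The curve has good reduction at $p$, and by Lemma \ref{close} this point is trivial modulo an ideal of valuation greater than $1/(p-1)$. The kernel of reduction modulo such an ideal is torsion-free. Since the genus is positive, $\sigma x=x$, a contradiction.
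\end{proof}

In the remaining layers we use Kato's theorem through the next lemma.

\begin{lemma}\label{vanish}
Let $x=(E,C)$ have $\Q(x)=K_n$ and $\lambda_x^m=\omega^\nu$, and let $y=(E,P)$ with $P$ a generator of $C$. Let $n_0\leq n$, and let $f$ be a weight $2$ newform of level $\ell$ and character $\omega^m$. Suppose that $L(f,\omega^{-\nu}\chi,1)\neq0$ for all $\chi\in\XX_t$ with $n_0<t\leq n$. Then, at every finite place,
\[\int_y^{\sigma y}\alpha_f=0\qquad\text{for all }\sigma\in G_{K_{n_0}(\mu_\ell)}.\]
\end{lemma}

\begin{proof}
Let $y_f$ be the projection to $V_f$ of $y$ minus a cusp. By the Manin--Drinfeld theorem the choice of cusp does not matter. For $\sigma\in G_{K_n}$ we have
\[\sigma y_f=\langle\lambda_x(\sigma)\rangle y_f=\omega^\nu(\sigma)y_f.\]
So $y_f$ is a sum of eigenvectors for $G_\Q$ with characters $\omega^\nu\chi$, where $\chi$ is a character of $\Gal(K_n/\Q)$. By Theorem \ref{kato}, only those $\chi$ of order at most $p^{n_0}$ occur. Hence $G_{K_{n_0}(\mu_\ell)}$ fixes $y_f$. The logarithm evaluated on $\alpha_f$ factors through the projection to $V_f$, and the lemma follows.
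\end{proof}

\section{Proof of Theorem \ref{nonvan}}

We compare the modular symbols of $f$ and $g$, as in Ash and Stevens \cite{as}. We cannot assume that $g$ is ordinary at $\ell$, and this dictates the choice of the divisor $\Theta$ below.

Let $F_g$ be the coefficient field of $g$. For $x\in\Q$ and $P\in\Z[z]$ of degree at most $m$, put
\[I(P,x)=\frac1\Omega\left(\int_x^\infty g(z)P(z)\,dz+\int_{-x}^\infty g(z)P(-z)\,dz\right),\]
with vertical paths of integration, and put $I(P,\infty)=0$. By Manin \cite{manin}, we can choose $\Omega\neq0$ so that all these numbers are integers of $F_g$. Write $I(P;x,x')=I(P,x)-I(P,x')$. For $\gamma\in\SL_2(\Z)$ with bottom row $(c,d)$ we have
\begin{equation}\label{equiv}
I(P;\gamma x,\gamma x')=I\big((cz+d)^mP(\gamma z);x,x'\big).
\end{equation}
For $n\geq1$, $\chi\in\XX_n$ and $N=N_n$, define the algebraic integer
\[\Lambda(\chi)=\sum_{b\bmod N}\overline\chi(b)\,I\big((Nz-b)^\nu,b/N\big).\]
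Since $\chi$ and $\nu$ are even, $\Lambda(\chi)$ is a non-zero multiple of $L(g,\chi,\nu+1)$.

\begin{lemma}\label{congruence}
Let $\ell$ be large and let $f$ be as in Theorem \ref{multone}. If $L(f,\omega^{-\nu}\chi,1)=0$, then $\Lambda(\chi)\equiv0\pmod\LL$.
\end{lemma}

\begin{proof}
By a symbol we mean a $\Gamma_1(\ell)$-invariant additive function on degree zero divisors on $\mathbb P^1(\Q)$. Put $\phi\{x,x'\}=I(1;x,x')\bmod\LL$. By \eqref{equiv}, this is a symbol on which $\langle d\rangle$ acts as $d^m$. For every prime $r$ we have
\[a_r(g)I(1,x)=\sum_{b\bmod r}I\Big(1,\frac{x+b}r\Big)+r^mI(1,rx).\]
So $\phi$ is an eigenvector for all Hecke operators, including $U_\ell$, with the eigenvalues of $f$ modulo $\LL$.

These eigenvalues are not Eisenstein. Their eigenspace among $\overline\F_\ell$-valued symbols is therefore their eigenspace in $H^1(X_1(\ell),\overline\F_\ell)$. This cohomology group is isomorphic as a Hecke module to $J_1(\ell)[\ell]\otimes\overline\F_\ell$, so the eigenspace has dimension $2$ by Theorem \ref{multone}. In characteristic zero the $f$-eigenspace also has dimension $2$. It is spanned over $\mathbb C$ by integration of $f$ and its composite with $x\mapsto-x$. It follows that $\phi$ is the reduction of an $\LL$-integral symbol in the $f$-eigenspace.

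Consequently, let $\Theta$ be a divisor with algebraic integer coefficients that is invariant under $x\mapsto-x$ modulo $\Gamma_1(\ell)$. If $\int_\Theta f\,dz=0$, then $\phi(\Theta)=0$. For $\nu=0$ we take $\Theta=\sum_b\overline\chi(b)\{b/N,\infty\}$, and the lemma follows.

For $\nu=m/2$ we take
\[\Theta=\sum_{a\in\F_\ell^\times}\ \sum_{b\bmod N}\omega^{-\nu}(a)\overline\chi(b)\,\big\{S(a+\ell b/N),S\infty\big\}.\]
Modulo $\Gamma_1(\ell)$, this is independent of the representatives $a,b$ and invariant under $x\mapsto-x$. Let $\overline f=\sum\overline{a_r}q^r$. By \eqref{fricke},
\[\int_\Theta f\,dz=\ell c_f\sum_{a,b}\omega^{-\nu}(a)\overline\chi(b)\int_{a/\ell+b/N}^\infty\overline f\,dz,\]
which is a multiple of $L(\overline f,\omega^\nu\chi,1)$. As $\overline{a_r}=\omega^{-m}(r)a_r$ for $\ell\nmid r$, this value is $L(f,\omega^{-\nu}\chi,1)=0$. Hence $\phi(\Theta)=0$.

On the other hand, \eqref{equiv} gives
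\[\phi\{S(a+\ell b/N),S\infty\}\equiv I\big((z+a)^m,\ell b/N\big).\]
In $\F_\ell[z]$ we have
\[\sum_{a\in\F_\ell^\times}a^{-\nu}(z+a)^m=-\binom m\nu z^\nu=-\binom m\nu N^{-\nu}(Nz-\ell b)^\nu.\]
Thus $\phi(\Theta)\equiv-\binom m\nu N^{-\nu}\chi(\ell)\Lambda(\chi)$, and the factor in front of $\Lambda(\chi)$ is a unit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonvan}]
Choose $n_0$ so that $\Lambda(\chi)\neq0$ for all $\chi\in\XX_n$ with $n>n_0$. For $\nu=m/2$ this is possible by Rohrlich's theorem \cite[Theorem 13.5(2)]{kato}, which says that only finitely many twists of $g$ of $p$-power conductor vanish at the centre. For $\nu=0$ we can take $n_0=0$, by the functional equation and the absolute convergence of the Euler product at $m+1$.

For $n>n_0$, let $R_n\neq0$ be the norm from $F_g$ to $\Q$ of $\prod_{\chi\in\XX_n}\Lambda(\chi)$. By \eqref{equiv} and the continued fraction of $b/N_n$, each $I((N_nz-b)^\nu,b/N_n)$ is a combination of $I(1,0),\dots,I(z^m,0)$ with integer coefficients of size $N_n^{O(1)}$. Hence
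\[\log|R_n|\ll np^n.\]

Fix $W$, and let $\ell$ be large with $w(\ell)\leq W$. As in Washington's work on class numbers \cite{washington}, we conjugate by Frobenius. The decomposition group of $\LL$ over $F_g$ acts on $\mu_{p^\infty}$ through a subgroup of $\Z_p^\times$ of index at most $eW[F_g:\Q]$. So if $\LL$ divides one $\Lambda(\chi)$ with $\chi\in\XX_n$, it divides $\gg p^n$ of them. As $\ell$ is unramified in $F_g(\mu_{p^\infty})$, we then have $\ord_\ell R_n\gg p^n$. For a given $n$ this happens for only $O(n)$ primes $\ell$.

Now sum over $p^n\leq X^7$ and apply Lemma \ref{congruence}. The conclusion of the theorem fails for only $O(\log^2X)$ primes $\ell\leq X$ with $w(\ell)\leq W$. The primes with $w(\ell)>W$ have density at most $1/W$, and $W$ is arbitrary.
\end{proof}

\section{Proof of Theorem \ref{typetwo}}

Let $\ell$ be large and suppose that $\lambda_x^m=\omega^{m/2}$. Restricting to inertia, we see that $a_{\mathfrak l}=6$ for every $\mathfrak l\mid\ell$. So we may assume that $\ell\equiv3\pmod4$. We work at the place $\LL$, with $\ord(\ell)=1$. Put $\zeta=\exp(2\pi\sqrt{-1}/\ell)$, and let $\varpi$ satisfy $\varpi^{\ell-1}=-\ell$ and $\varpi\equiv\zeta-1\pmod{\varpi^2}$.

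Consider the family
\[E_t\colon\ \mathsf y^2=\mathsf x^3+\mathsf x+t\]
over $\Z_\ell[[t]]$. Its Hasse invariant has a simple zero at $t=0$. Let $\UU$ be the space of pairs $(t,P)$ with $|t|<1$ and $P\in E_t$ of order $\ell$. It is an open subset of the algebraic curve of all pairs $(t,P)$, which maps to $X_1(\ell)$.

Averaging $a^{-1}[a]^*(-\mathsf x/\mathsf y)$ over $a\in\mu_{\ell-1}(\Z_\ell)$ gives a parameter $z$ of the formal group with $[a](z)=az$ for these $a$. Then $[\ell](z)=\ell z+sz^\ell$, where $s\in\Z_\ell[[t,z]]$ is congruent to the Hasse invariant modulo $(\ell,z)$. In particular $\Z_\ell[[t,z]]=\Z_\ell[[s,z]]$. The space $\UU$ is defined by $sz^{\ell-1}=-\ell$. It is therefore the annulus $|\varpi|<|u|<1$, where
\[z=\varpi/u,\qquad s=u^{\ell-1}.\]
The operator $\langle a\rangle$ multiplies $u$ by $\omega(a)^{-1}$. The isomorphism $E_t\to E_{-t}$ given by $(\mathsf x,\mathsf y)\mapsto(-\mathsf x,\sqrt{-1}\,\mathsf y)$ multiplies $u$ by a primitive fourth root of unity, and does not change the image in $X_1(\ell)$.

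Let $\mathcal C\subset\UU$ be the circle $|u|=|\varpi|^{1/2}$. On it put
\[v=u/\varpi^{1/2},\qquad T=v^{2(\ell-1)}.\]
The groups $\mu_{\ell-1}$ and $\mu_4$ generate $\mu_{2(\ell-1)}$. So points of $\mathcal C$ with the same value of $T$ have the same image in $X_0(\ell)$.

\begin{lemma}\label{circle}
Let $x=(E,C)$ satisfy $\lambda_x^m=\omega^{m/2}$, and let $P$ generate $C$. Every conjugate of $(E,P)$ over $\Q$ lies in the image of $\mathcal C$.
\end{lemma}

\begin{proof}
The hypothesis is stable under conjugation, so it is enough to treat $(E,P)$. Since $j(E)\equiv1728$, this point is in the image of $\UU$. Let $L$ be the extension of degree $4$ in Proposition \ref{local}(2). The valuation of the formal parameter of $P$ can be computed on a good model over $L$. It is the same for all generators of $C$, and the product of their parameters lies in $L$. So it equals $r/(4(\ell-1))$ for an integer $r$, and $0<r<4$ because $|\varpi|<|z|<1$.

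The absolute Galois group of $L$ then acts on $C$ by $\theta^r$, where $\theta$ is its fundamental character of level $1$. As $\omega=\theta^4$ on this group, $a_{\mathfrak l}=6$ gives $12r\equiv24\pmod{\ell-1}$. Hence $r=2$, that is, $|z|=|\varpi|^{1/2}$.
\end{proof}

The first half of the next proof is an elementary version of the comparison between weight $2$ forms and differentials on the Igusa curve; compare \cite{gross}.

\begin{lemma}\label{expansion}
Let $g$ be a fixed normalized cuspidal eigenform of level $1$ and weight $m+2$ with a simple zero at $\sqrt{-1}$. Let $\ell$ be large and let $f$ be as in Theorem \ref{multone}. A non-zero multiple of $\alpha_f$ has on $\UU$ a primitive
\[F=v^{-m}\Phi(T),\]
where $\Phi$ is a Laurent series with integral coefficients whose reduction is a non-zero combination of $T^{-2},T^{-1},1,T$.
\end{lemma}

\begin{proof}
Write $\alpha_f=\psi\,du/u$ on $\UU$. By the two symmetries above, the exponents of $u$ in $\psi$ are congruent to $-m$ modulo $\ell-1$ and divisible by $4$. Hence
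\[\psi=\sum_{i\in\Z}c_iu^{n_i},\qquad n_i=2i(\ell-1)-m\neq0.\]
We claim that
\begin{equation}\label{bounds}
|c_1|=1,\qquad|c_i|\leq1,\qquad|c_i\varpi^{n_i}|\leq|\ell|^{-2}.
\end{equation}

Regard modular forms on $\Gamma_1(\ell)$ as functions on $\UU$ by evaluating them at $(E_t,P,d\mathsf x/2\mathsf y)$. If the $q$-expansions of a form at all cusps have coefficients bounded by $B$, then this function is bounded by $B$. Indeed, the $k$-th elementary symmetric function of its values at the various $P$ is a form of level $1$ with coefficients bounded by $B^k$. In particular, $|f|\leq|\ell|^{-2}$ on $\UU$ by \eqref{fricke}.

The Kodaira--Spencer isomorphism gives
\[\psi=f\cdot\kappa\cdot u\frac{dt}{du},\qquad\kappa=\frac{\pm3}{4+27t^2}.\]
Moreover $u\,dt/du=(\ell-1)s\,\partial t/\partial s-z\,\partial t/\partial z$ lies in $\Z_\ell[[s,z]]$. So $|\psi|\leq|\ell|^{-2}$ on $\UU$. Letting $|u|\to|\varpi|$ proves the last bound in \eqref{bounds}.

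For the other two, consider the weight $2$ form $h=\varpi^2\mathsf x(P)$. On the Tate curve its expansion is congruent to the constant $a^{-2}$ when $P=\zeta^a$, and is divisible by $\varpi^2$ when $P\notin\mu_\ell$. At $P=\zeta^a$ the expansion of $f$ is congruent to $a^mg$. Therefore all the expansions of
\[(fh^{m/2}-g)h^\ell\]
are congruent to zero, and this form is bounded on $\UU$ by a constant less than $1$.

On bounded functions on $\UU$, the norm $\|\sum b_nu^n\|=\sup|b_n|$ is multiplicative. Functions of norm at most $1$ reduce to Laurent series in $u$. For elements of $\Z_\ell[[s,z]]$ the reduction is obtained by setting $z=0$ and $s=u^{\ell-1}$. So $h$ reduces to $u^2$, and it follows that $\|fh^{m/2}-g\|<1$.

The reductions of $t$ and of $u\,dt/du$ have order exactly $\ell-1$ in $u$. The function $g$ is a fixed polynomial in $t$ with a simple zero at $0$, so for large $\ell$ its reduction also has order $\ell-1$. Thus $\|\psi\|=1$, and the reduction of $\psi$ has order $2(\ell-1)-m=n_1$. This proves \eqref{bounds}.

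Termwise integration gives the primitive $v^{-m}\sum d_iT^i$, with $d_i=c_i\varpi^{n_i/2}/n_i$. Put $\eta=m/(2(\ell-1))$. For large $\ell$ the integers $n_1,n_2,n_{-3}$ are prime to $\ell$, and $|n_i|\leq(2|i|+1)\ell$ in the archimedean sense. So $\ord n_i\leq i-2$ for $i\geq2$, and $\ord n_i\leq-i-3$ for $i\leq-3$. By \eqref{bounds},
\begin{align*}
\ord d_1&=1-\eta,\\
\ord d_i&\geq i-\eta-\ord n_i\geq2-\eta&&(i\geq2),\\
\ord d_i&\geq-i-2+\eta-\ord n_i\geq1+\eta&&(i\leq-3).
\end{align*}
The smallest valuation is therefore attained only for indices $-2\leq i\leq1$. Dividing by a coefficient of smallest valuation gives the lemma.
\end{proof}

We do not know the four coefficients in Lemma \ref{expansion}, and $T$ has large degree in $v$. Using two weights lets us eliminate $v$.

\begin{lemma}\label{fibres}
Let $F_1=v^{-m}\Phi_1(T)$ and $F_2=v^{-3m}\Phi_2(T)$, with $\Phi_1,\Phi_2$ as in Lemma \ref{expansion}. On a subset of $\mathcal C$ where both $F_1$ and $F_2$ are constant, $T$ takes at most $m$ values.
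\end{lemma}

\begin{proof}
Suppose that a Laurent series converges on the unit circle and has non-zero reduction, with exponents in an interval of length $k$. By Weierstrass preparation it has at most $k$ zeros on the circle.

Let $\gamma_1,\gamma_2$ be the two constants. If $\gamma_1=0$, then $\Phi_1(T)=0$, which leaves at most $3$ values. If the reduction $\overline\Phi_1$ is constant, then $\gamma_1$ is a unit, and $\Phi_1(v^{2(\ell-1)})-\gamma_1v^m$ has at most $m$ zeros $v$.

In the remaining case, $\overline\Phi_1^{\,3}$ has a term of degree at least $3$ or at most $-3$. It is therefore linearly independent of $\overline\Phi_2$. Our values of $T$ are zeros of $\gamma_2\Phi_1^3-\gamma_1^3\Phi_2$. After scaling, this series has non-zero reduction with exponents in $[-6,3]$, so it has at most $9\leq m$ zeros.
\end{proof}

In a fixed layer we can use the classical argument of Mazur and Momose.

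\begin{lemma}\label{fixedlayer}
Fix $n$. The primes $\ell$ for which some point $x$ has $\Q(x)=K_n$ and $\lambda_x^m=\omega^{m/2}$ have density zero.
\end{lemma}

\begin{proof}
Let $r\geq5$ be a prime that splits completely in $K_n$, and let $\ell$ be large in terms of $r$. Apply Proposition \ref{local}(3) above $r$. Potentially multiplicative reduction would give $r^{m/2}\equiv1\pmod\ell$, which is false. So a root $\beta$ of $X^2-bX+r$ satisfies $\beta^m\equiv r^{m/2}$ modulo a prime above $\ell$, and hence $\beta^m=r^{m/2}$.

Then $\beta/\overline\beta$ is a root of unity, so $b^2/r=2+\beta/\overline\beta+\overline\beta/\beta$ is an integer. As $r\geq5$ and $b^2\leq4r$, we get $b=0$. Thus $-r$ is a square modulo $\ell$. Using $k$ primes $r$ shows that our set has upper density at most $2^{-k}$, and $k$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{typetwo}]
The product of $\Delta^{m/12-1}$ with the Eisenstein series of weight $14$ is a cusp form of weight $m+2$ with a simple zero at $\sqrt{-1}$. Every form of this weight vanishes there, so some normalized cuspidal eigenform $g_1$ has a simple zero there. Choose $g_2$ of weight $3m+2$ in the same way.

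Apply Theorem \ref{nonvan} to $g_1$ with $\nu=m/2$, and to $g_2$ with $\nu=3m/2$. We obtain an integer $n_0$ that works for both and, for almost all $\ell$, newforms $f_1$ and $f_2$. Lemma \ref{expansion}, applied with $m$ and with $3m$, gives primitives $F_1$ and $F_2$.

Let $\lambda_x^m=\omega^{m/2}$ and $\Q(x)=K_n$ with $n>n_0$. By Proposition \ref{high}, $p^n\leq\ell^7$. Lift each element of $\Gal(K_n/K_{n_0})$ to some $\sigma\in G_{K_{n_0}(\mu_\ell)}$, and let $y=(E,P)$ lie above $x$. By Lemma \ref{circle}, the points $\sigma y$ lift to $\mathcal C$. By Lemma \ref{vanish} and Proposition \ref{stoll}, both $F_1$ and $F_2$ are constant on these lifts. Their images in $X_0(\ell)$ are $p^{n-n_0}$ distinct points, so their values of $T$ are distinct. Lemma \ref{fibres} now gives
\[p^n\leq mp^{n_0}.\]
This bound does not depend on $\ell$, and Lemma \ref{fixedlayer} finishes the proof.
\end{proof}

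\section{Proof of Theorem \ref{main}}

We first carry out Momose's classification uniformly in the layer.

\begin{lemma}\label{types}
Fix $W$ and $M$, and put $m=12M$. Let $\ell$ be large, with $w(\ell)\leq W$ and $\gcd(\ell-1,h_n)\mid M$ for all $n$. Every non-cuspidal point $x=(E,C)$ of $X_0(\ell)(K_\infty)$ satisfies one of the following:
\begin{enumerate}
\item $\lambda_x^m\in\{1,\omega^m\}$, and $E$ has potentially multiplicative reduction at $\mathfrak p$;
\item $\lambda_x^m=\omega^{m/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Q(x)=K_n$, and let $K_t$ be the decomposition field of $\ell$ in $K_n$, so that $p^t\leq W$. For $\tau\in\Gal(K_t/\Q)$, let $a_\tau$ be the exponent $a_{\mathfrak l}$ at the prime of $K_n$ above $\tau^{-1}(\LL\cap K_t)$. Fix a Minkowski unit $\epsilon$ of $K_t$, that is, a unit whose conjugates satisfy only the multiplicative relations coming from the norm.

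Artin reciprocity for $\lambda_x^{12}$, applied to $\epsilon$, gives
\[\Big(\prod_\tau\tau(\epsilon)^{a_\tau}\Big)^{p^{n-t}}\equiv1\pmod\LL.\]
The product reduces to an element of $\F_\ell^\times$, and the $p$-part of $\ell-1$ divides $N_0w(\ell)$. So we may replace the exponent $p^{n-t}$ by $N_0w(\ell)$. If the $a_\tau$ are not all equal, the product is not a root of unity, and $\ell$ divides one of finitely many non-zero integers. As $\ell$ is large, all the $a_\tau$ have a common value $a$.

The character $\lambda_x^{12}\omega^{-a}$ is then unramified at all places. Its order divides $\gcd(\ell-1,h_n)$, so $\lambda_x^m=\omega^{aM}$. Now apply Proposition \ref{local}(3) at $\mathfrak p$, which has norm $p$. In the potentially multiplicative case $p^{aM}\equiv1$ or $p^m\pmod\ell$, so $a\in\{0,12\}$. Otherwise $\beta^m\equiv p^{aM}$ for one of finitely many algebraic integers $\beta$ of complex absolute value $\sqrt p$. For large $\ell$ this is an equality, and $a=6$.
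\end{proof}

The first case yields to Mazur's formal immersion at a cusp.

\begin{lemma}\label{typeone}
Let $m$ be a positive multiple of $24$. For almost all $\ell$, no point $x$ satisfies Lemma \ref{types}(1).
\end{lemma}

\begin{proof}
Take $f$ from Theorem \ref{nonvan}, for any $g$ of weight $m+2$ and $\nu=0$. Passing to the dual isogeny if necessary, we may assume that $\lambda_x^m=1$. Let $\Q(x)=K_n$. Then $n\geq1$ by Mazur's theorem, and $p^n\leq\ell^7$ by Proposition \ref{high}.

Fix a place above $p$. Choose $\sigma$ in its inertia group restricting to a generator of $\Gal(K_n/K_{n-1})$. It fixes $\mu_\ell$, so Lemma \ref{vanish} gives $\int_y^{\sigma y}\alpha_f=0$ for $y=(E,P)$ above $x$.

The points $y$ and $\sigma y$ reduce to the same cusp of $X_1(\ell)$. The map to $X_0(\ell)$ is \'etale at that cusp. So the standard parameter $t$ over $\Z_p$ at the cusp $\infty$ or $0$ of $X_0(\ell)$ is a coordinate on their residue disc. There $\alpha_f$ is a non-zero multiple of $\sum b_rt^{r-1}dt$, where $b_r=a_r$ for all $r$ or $b_r=\overline{a_r}$ for all $r$.

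Put $t_0=t(x)$ and $\delta=\sigma t_0-t_0$. Then $\delta\neq0$ because $\sigma x\neq x$, and
\[0=\sum_{r\geq1}\frac{b_r}r\big((t_0+\delta)^r-t_0^r\big)=\sum_{i\geq1}\frac{\delta^i}i\sum_{r\geq i}\binom{r-1}{i-1}b_rt_0^{r-i}.\]
The inner sums are integral, and the one with $i=1$ is a unit. By Lemma \ref{close}, $\ord_p(\delta^i/i)>\ord_p\delta$ for $i\geq2$. So the right-hand side has the same valuation as $\delta$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\varepsilon>0$. Take $W>1/\varepsilon$ and take $M$ as in Lemma \ref{gcd}. We may assume that $M$ is even. The hypotheses of Lemma \ref{types} hold outside a set of primes of upper density at most $2\varepsilon$. By Lemma \ref{typeone} and Theorem \ref{typetwo}, each of its two cases occurs only for a set of primes of density zero. So the primes $\ell$ for which $X_0(\ell)(K_\infty)$ has a non-cuspidal point have upper density at most $2\varepsilon$. This set does not depend on $\varepsilon$, so it has density zero.
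\end{proof}

\section{Examples and exceptional primes}\label{sec:examples}

Points of Type 2 do occur in the tower, and they need not be rational. Suppose that $E$ has complex multiplication by a maximal order in which $\ell$ ramifies, say $(\ell)=\mathfrak l^2$, and take $C=E[\mathfrak l]$. On a subgroup of index $2$, the Galois group acts on $C$ and on $E[\ell]/C$ by the same character. Hence $\lambda_x^4=\omega^2$. The discriminant $-163$ gives such a point over $\Q$ with $\ell=163$. The discriminant $-88$ gives one with $\ell=11$ and $\Q(x)=\Q(\sqrt2)$, the first layer for $p=2$.

Theorem \ref{main} also depends on the base field. Over the cyclotomic $\Z_p$-extension of $\Q(\sqrt{-1})$, the curve $\mathsf y^2=\mathsf x^3+\mathsf x$ has an $\ell$-isogeny for every prime $\ell\equiv1\pmod4$.

We expect the exceptional set in Theorem \ref{main} to be finite. Our proof discards four kinds of primes $\ell$: those with $w(\ell)$ large, those for which $\ell-1$ shares a large factor with some $h_n$, those dividing some $\Lambda(\chi)$ in the relevant range, and those left over by Lemma \ref{fixedlayer}. There are infinitely many primes of the first kind, and for them we cannot show that the exponents $a_{\mathfrak l}$ are all equal.

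\end{document}
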